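\documentclass{amsart}
\usepackage{amsmath, amsfonts, amssymb, amsthm}

\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\bfA}{\mathbf{A}}
\newcommand{\bfC}{\mathbf{C}}
\newcommand{\bfD}{\mathbf{D}}
\newcommand{\bfF}{\mathbf{F}}
\newcommand{\bfQ}{\mathbf{Q}}
\newcommand{\bfT}{\mathbf{T}}
\newcommand{\bfW}{\mathbf{W}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\ov}{\overline}
\newcommand{\Qpb}{\overline{\mathbf{Q}}_p}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
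\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ex}{ex}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Finiteness of cusp forms in $\fp$-adic towers]{On the finiteness of cohomological cusp forms in $\fp$-adic towers over number fields with a complex place}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F75 (primary), 11F33, 11F80 (secondary)}

\begin{abstract}
We prove that over a number field $F$ with a complex place, and for a prime $\fp$ with $F_{\fp}=\bfQ_p$, there are up to twist only finitely many cohomological cusp forms on $\GL_2$ of given weight and given level away from $\fp$. In particular, the level of a Bianchi form cannot be raised at a split prime beyond a bounded power, and the cuspidal cohomology in the corresponding congruence tower is either zero or grows like the cube root of the volume. This answers a question of Calegari and Emerton \cite{CE}. The main step is a theorem of Manin--Mumford type for de Rham points in one-parameter families of local Galois representations.
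\end{abstract}

\maketitle

\section{Introduction}

For classical modular forms, raising the level at a prime $p$ always produces new forms. For fixed $N$ and even $k\geq 2$ the number of newforms in $S_k(\Gamma_0(Np^n))$ grows like $p^n$, and at the first step Ihara's lemma shows which forms of level $N$ are congruent to new ones \cite{Ribet}, \cite{Diamond}. Over an imaginary quadratic field $F$ the situation is different. Klosin \cite{Klosin} studied Ihara's lemma over $F$ and explained why torsion in degree two cohomology prevents it from giving level-raising congruences in characteristic zero. Calegari and Venkatesh \cite{CV} raised the level of torsion classes, but the classes they obtain need not lift.

This leaves open how many forms in characteristic zero one gains by raising the level at a prime $\fp$ of $F$. Let $\fp$ be split, and let $\Gamma(\fp^n)$ be the principal congruence tower of a congruence subgroup $\Gamma\subset\SL_2(\Oo_F)$, so that the volume grows like $p^{3n}$. Calegari and Emerton \cite[\S 3]{CE} proved that
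$$\dim H^1_{\rm cusp}(\Gamma(\fp^n),V)\ll p^{2n}.$$
They observed that the oldforms attached to a single newform contribute $\gg p^n$, and asked whether this lower bound is ever the true rate of growth. There are also towers with no cuspidal cohomology at all \cite{CD}, \cite{BE}.

We show that the lower bound is always the true rate, because the supply of newforms runs out. This holds over every number field that is not totally real.

\begin{thm}[Theorem \ref{main}]\label{intro1}
Let $F$ be a number field with a complex place, $\fp$ a prime of $F$ with $F_{\fp}=\bfQ_p$, and $\fN$ an ideal prime to $\fp$. Fix a weight $V$. Up to twist by characters of finite order, there are only finitely many cuspidal cohomological representations of $\GL_2(\bfA_F)$ of weight $V$ whose conductor divides $\fN\fp^n$ for some $n$.
\end{thm}

There is no condition on $p$, on residual representations or on the local component at $\fp$. The condition $F_\fp=\bfQ_p$ cannot be dropped: over an imaginary quadratic field the conclusion holds if and only if $\fp$ is split.

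\begin{cor}[Corollaries \ref{newforms} and \ref{betti}]
Let $F$ be imaginary quadratic and let $\fp$ be split.
\begin{itemize}
\item[(i)] For all large $n$ there is no Bianchi newform of weight $k$ on $\Gamma_0(\fN\fp^n)$.
\item[(ii)] Either $H^1_{\rm cusp}(\Gamma(\fp^n),V)=0$ for all $n$, or its dimension is $\asymp p^n$.
\end{itemize}
The dichotomy in \textup{(ii)} also holds for the first Betti numbers of closed congruence arithmetic hyperbolic $3$-manifolds, at every prime with $F_\fp=\bfQ_p$ that splits the quaternion algebra.
\end{cor}

The proof rests on a local statement (Theorem \ref{local}). If a one-parameter formal family of two-dimensional representations of $G_{\bfQ_p}$ has infinitely many de Rham points of one weight, with growing conductors and with fields of definition not much larger than the conductors force, then it has de Rham points of infinitely many weights. To prove this we go to the characteristic $p$ point at the boundary of the family and split the $(\varphi,\Gamma)$-module on a small annulus. The exponent of this splitting, multiplied by a logarithm, has the absolute value of a bounded analytic function. The de Rham points force that function to vanish, and this allows one of the two summands to be extended across the annulus. The argument occupies section \ref{sectionlocal}. In section \ref{sectionglobal} we use the $p$-adic local Langlands correspondence to find such a family in completed cohomology. Its de Rham points of other weights would give cusp forms whose weights differ at two complex conjugate embeddings, and there are none. We use neither global Galois representations nor Ihara's lemma.

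The closest earlier results concern ordinary forms. For these the family maps to weight space, and Serban \cite{Serban}, following Hida \cite{Hida} and Calegari--Mazur \cite{CM}, controlled its classical points by a Manin--Mumford theorem for formal tori. For supercuspidal forms, and for principal series forms of varying slope, no map to weight space is given. Marshall \cite{Marshall} and Hu \cite{Hu} refined the method of \cite{CE} to obtain further power savings. The observation that Pa\v{s}k\=unas' theory confines a cotorsion representation of $\GL_2(\bfQ_p)$ to a curve is due to Hu, who used it modulo $p$. Points of characteristic $p$ at the boundary of a family come from work on the eigencurve \cite{AIP}, \cite{LWX}, and our exponent is a rank one case of the exponent of a $p$-adic differential equation \cite{ChM}. The consequences for level raising and for Betti numbers are drawn in section \ref{sectionlevel}.

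\section{Preliminaries}\label{Preliminaries}

We normalize $v(p)=1$ and $|p|=1/p$. Put $K=\bfQ_{p^2}(\mu_{p^3})$. This field contains every quadratic extension of $\bfQ_p$, also for $p=2$. The group $\Gamma_K=\Gal(K(\mu_{p^\infty})/K)=1+p^3\bfZ_p$ is topologically generated by $\gamma=1+p^3$. Let $E\supset K$ be a finite extension of $\bfQ_p$, which we enlarge when necessary, with ring of integers $\Oo$, uniformizer $\varpi$ and residue field $\bfF$. The cyclotomic character $\varepsilon$ has weight $1$.

\subsection{Inertial types}
We call $\rho:G_{\bfQ_p}\to\GL_2(\Qpb)$ \emph{regular of gap $k$} if it is de Rham and its Hodge--Tate weights differ by $k\geq1$. The inertial type of a de Rham $\rho$ is the restriction to inertia of its Weil--Deligne representation. We write $m(\rho)$ for the order of the image of $I_K$ in $\PGL_2$ under the inertial type.

\begin{lemma}\label{types}
Let $\rho_n$ be de Rham representations with a common determinant and with $m_n:=m(\rho_n)\to\infty$. After passing to a subsequence, there are finite order characters $\theta,\theta'$ of $G_K$, a continuous homomorphism $\ell:G_K\to\bfZ_p$, a constant $\kappa\in E^\times$ and $\xi_n\in\mu_{p^\infty}$ such that the characters
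$$\chi_z=\theta z^{\ell},\qquad \chi'_z=\theta'z^{-\ell}\qquad(|z-1|<1)$$
have the following properties:
\begin{itemize}
\item[(i)] the type of $\rho_n$ is $\chi_{\xi_n}\oplus\chi'_{\xi_n}$ on $I_K$, and $\xi_n$ has order $\asymp m_n$;
\item[(ii)] every Sen weight of $\chi_z$ is $\pm\kappa\log z$.
\end{itemize}
\end{lemma}

\begin{proof}
Primitive types have bounded projective image. So we may assume that all the types are principal series, or that all are induced from one quadratic extension $K'\subset K$. In the first case they are given by two characters of $\bfZ_p^\times$ with fixed product, and we take for $\ell$ a multiple of $\log\varepsilon$. In the second they are given by a character of $\Oo_{K'}^\times$ whose restriction to $\bfZ_p^\times$ lies in a finite set. The group $\Oo_{K'}^\times/\bfZ_p^\times$ is the product of $\bfZ_p$ and a finite group, and we take for $\ell$ the homomorphism given by a multiple of $a\mapsto\log(a/\ov a)$. In both cases there are finitely many possibilities for $\theta$ and $\theta'$.
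\end{proof}

For any $a\geq0$ we may replace $(\ell,\kappa,\xi_n)$ by $(p^a\ell,p^a\kappa,\xi_n^{1/p^a})$. We refer to this as \emph{rescaling} $\ell$.

\subsection{The boundary annulus and $(\varphi,\Gamma)$-modules}\label{phigamma}
A \emph{boundary annulus} $\mA$ with coordinate $x$ is the spectrum of the Tate ring $\Oo[[x]]\langle\varpi/x^e\rangle[1/x]$. To shrink $\mA$ is to increase $e$. It has one point $y_\infty$ of characteristic $p$, with residue field $\bfF((x))$. The complement of $y_\infty$ is the rigid annulus $0<v(x)\leq v(\varpi)/e$, whose $\Qpb$-points we call classical. For a classical point $y$ put
$$N=N(y)=1/v(x(y)),\qquad\text{so that}\qquad |x|^N=1/p.$$
Implied constants never depend on $y$, and $O(1/N)$ denotes an element of $p$-adic absolute value $\ll1/N$. Because $E$ is discretely valued, Newton polygons show:
\begin{equation}\label{bounded}
\parbox{0.82\textwidth}{if $\Phi\neq0$ is a bounded analytic function over $E$ on the rigid annulus, then $|\Phi(y)|$ tends to a non-zero limit as $N(y)\to\infty$.}
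\end{equation}

Let $T$ be the usual cyclotomic variable, $Z=1+T$ and $t=\log Z$. Thus $\varphi(Z)=Z^p$ and $\gamma(Z)=Z^{1+p^3}$. With coefficients in $E$, the Robba ring of $K$ is a product of two copies of the Robba ring in $T$, exchanged by $\varphi$. When $\varphi$ plays no role we work on one fixed copy. We need the following facts.

\begin{itemize}
\item[(D1)] Let $R$ be an affinoid or pseudoaffinoid algebra with pseudo-uniformizer $x$, for instance the ring of $\mA$. A continuous representation $\rho$ of $G_K$ on a finite projective $R$-module has a $(\varphi,\Gamma_K)$-module $D(\rho)$. It is a vector bundle on the relative annulus $|x|^b\leq|T|<1$ for some $b>0$, and is compatible with specialization (\cite{BC}, \cite[Theorem 1.1]{Bellovin}).

\item[(D2)] Over a finite extension of $E$, a $\varphi$-equivariant map between such modules that is defined near $|T|=1$ extends to any annulus $r\leq|T|<1$ on which both are defined. To see this, apply the left inverse $\psi$ of $\varphi$ to its matrix.

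\item[(D3)] Let $\rho$ be a representation of $G_{\bfQ_p}$ over such a field, and let $\nabla$ be the derivative of the action of $\Gamma_K$. At any point $Z=\zeta\in\mu_{p^\infty}$ of the annulus, the eigenvalues of $\nabla$ on the fibre of $D(\rho)$ are the Sen weights of $\rho$. Moreover, $\rho$ is de Rham if and only if the completion of $D(\rho)$ at $\zeta$ has a basis of eigenvectors of $\nabla$ with integer eigenvalues \cite[\S5]{Berger}. We call the eigenvalue of $\nabla$ on the fibre of a rank one module its \emph{weight} at $\zeta$.

\item[(D4)] For $\rho_n$ as in Lemma \ref{types} there is a $\Gamma_K$-equivariant isomorphism
$$\bigl(D(\chi_{\xi_n})\oplus D(\chi'_{\xi_n})\bigr)[1/t]\cong D(\rho_n)[1/t]$$
on any annulus $r\leq|T|<1$ on which the three modules are defined. It is rational over the field generated by $\xi_n$ and the coefficients of $\rho_n$, and it commutes with $\varphi$ up to a constant on each summand. Indeed, $\rho_n\otimes\chi_{\xi_n}^{-1}$ and $\rho_n\otimes\chi_{\xi_n}'^{-1}$ each have $D_{\rm cris}$ of rank one over $K$, and one applies Berger's comparison theorem \cite[\S3]{Berger} and (D2).
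\end{itemize}

If $\gamma$ multiplies a basis vector of a rank one module by $c$, we call $c$ its \emph{cocycle}. Then $\gamma$ acts on coordinates as $c\gamma$. On the discs and annuli used below $\gamma$ acts trivially on the reduction, and it follows that $|c-1|<1$. Indeed, the cocycle of $\gamma^{p^h}$ tends to $1$ and has the same reduction as $c^{p^h}$.

\subsection{Banach representations}\label{banach}
Put $G=\GL_2(\bfQ_p)$. For $n\geq2$ let $H_n\subset\SL_2(\bfZ_p)$ be the principal congruence subgroup of level $p^n$, which we also view as an open subgroup of $\PGL_2(\bfQ_p)$. Let $\Pi$ be an admissible unitary $E$-Banach representation of $G$ with locally algebraic central character $\omega_p$, and let $M$ be the dual of its unit ball. An irreducible algebraic representation $W$ of $G$ is \emph{compatible} if its central character is $\omega_p^{-1}$ near $1$. The following hold for every $p$, after enlarging $E$.

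\begin{itemize}
\item[(B1)] The module $M$ lies in a finite product of blocks of the category dual to that of locally finite smooth representations with central character $\omega_p$. This product has a projective generator $P$, and $\Hom(P,-)$ identifies it with the category of pseudocompact modules over $\mE=\End(P)$. The ring $\mE$ is a finite algebra over a finite product $R$ of deformation rings of two-dimensional pseudorepresentations of $G_{\bfQ_p}$ with determinant $\omega_p\varepsilon$ (\cite{Paskunas}, \cite[Theorems 1.2, 1.3]{PT}). The module $\Hom(P,M)$ is finitely generated, and $P$ is projective over $\Oo[[H_n]]$ \cite{EP}, \cite{Paskunas}.

\item[(B2)] For $y\in\Spec R(\Qpb)$ let $\rho_y$ be the corresponding semisimple representation. Let $\Pi'$ be an absolutely irreducible representation on which $R$ acts through $y$. If $\rho_y=\delta_1\oplus\delta_2$, then $\Pi'$ is a subquotient of the continuous induction of $\delta_1\otimes\delta_2\varepsilon^{-1}$ or of $\delta_2\otimes\delta_1\varepsilon^{-1}$. If $\Pi'\otimes W$ has non-zero smooth vectors, then $\rho_y$ is regular of gap $\dim W$. Conversely, if $\rho_y$ is irreducible and regular of gap $k$, there is a compatible $W$ of dimension $k$ such that $\Pi'\otimes W$ contains an infinite-dimensional smooth representation with the inertial type of $\rho_y$ (\cite{Colmez}, \cite{CDP}, \cite{Paskunas}, \cite{PT}).

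\item[(B3)] The ordinary part $\Ord\Pi$ is an admissible representation of the diagonal torus. For a unitary character $\delta$ of this torus, $\Hom_G(\Ind\delta,\Pi)=\Hom(\delta,\Ord\Pi)$, where the induction is continuous and from the opposite Borel subgroup \cite{EmertonOrd}.
\end{itemize}

\subsection{Cohomology}\label{cohomology}
Let $F$ and $\fp$ be as in Theorem \ref{intro1}. A weight is an irreducible algebraic representation $V=\bigotimes_{\tau:F\to\bfC}V_\tau$ of $\GL_2(F\otimes\bfC)$. A cuspidal representation has weight $V$ if it contributes to cohomology with coefficients in $V$. We choose $\Qpb\cong\bfC$ so that the embedding $\tau_0:F\to F_\fp\subset\bfC$ is \emph{not real}, and write $V=V_{\tau_0}\otimes V^0$.

Fix the central character $\omega$ of some cuspidal representation of weight $V$, and let $\omega_p$ be its $p$-adic avatar. Fix a neat level $U^\fp$ away from $\fp$ on whose centre $\omega$ is trivial, and put
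$$Y_n=\PGL_2(F)\backslash\PGL_2(\bfA_F)/U^\fp H_nK_\infty,$$
where $K_\infty$ is maximal compact. We let $U^\fp$ act on a lattice in $V^0$ through the other primes above $p$, let $H_n$ act trivially, and let the centre act by $\omega_p^{-1}$. This defines a local system $V^0_\Oo$ on $Y_n$. The completed cohomology
$$\Pi_j=\Bigl(\varprojlim_s\varinjlim_nH^j(Y_n,V^0_\Oo/\varpi^s)\Bigr)[1/p]$$
is a representation of $G$ as in section \ref{banach}. It carries a commuting action of the algebra $\bfT$ generated over $\Oo$ by the operators $T_v$ at the places $v\nmid p$ where $U^\fp$ is maximal. For compatible $W$ there is a $\bfT$-equivariant spectral sequence \cite{Emerton}
\begin{equation}\label{ss}
E_2^{i,j}=H^i(H_n,\Pi_j\otimes W)\Longrightarrow H^{i+j}(Y_n,V^0\otimes W).
\end{equation}
Since $F$ has a complex place, the dual of $\Pi_j$ is a torsion module over $\Oo[[H_2]]$ \cite[proof of Theorem 3.4]{CE}. By a theorem of Harris \cite[Theorem 2.1]{CE}, every $\Pi$ with this property satisfies
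\begin{equation}\label{harris}
\dim(\Pi\otimes W)^{H_n}\ll_W p^{2n}.
\end{equation}

Suppose that $U^\fp$ contains the principal congruence subgroup of level $\fM$, and let $\mC$ be the ray class group of conductor $\fM p^\infty\infty$. We call $\lambda:\bfT\to\Qpb$ \emph{Eisenstein} if there is a continuous character $\chi$ of $\mC$ such that, for all $v$, the value $\chi(v)$ is a root of $X^2-\lambda(T_v)X+\mathrm{N}v\cdot\omega_p(v)$.

\begin{lemma}\label{eis}
\begin{itemize}
\item[(i)] The eigenvalues of a cuspidal representation of weight $V$ are not Eisenstein.
\item[(ii)] If $W$ is compatible and $\dim W\neq\dim V_{\ov\tau_0}$, then every system of eigenvalues in $H^*(Y_n,V^0\otimes W)$ is Eisenstein.
\item[(iii)] Let $A$ be a $\bfT$-algebra that is complete, semilocal and noetherian with finite residue fields. Then the Eisenstein points of $\Spec A[1/p]$ form a closed set.
\end{itemize}
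\end{lemma}

\begin{proof}
(i) Otherwise the Hecke polynomials are the characteristic polynomials of an abelian semisimple $p$-adic representation that is rational over a number field. Such a representation is locally algebraic \cite{Henniart}. So the Satake parameters are those of a sum of two Hecke characters, which contradicts \cite{JS}.

(ii) The coefficient system is not conjugate self-dual, so the interior cohomology vanishes and the cohomology injects into that of the boundary. The latter is induced from algebraic Hecke characters \cite{Harder}.

(iii) Divide $A\widehat\otimes\Oo[[\mC]]$ by the relations $[v]^2-T_v[v]+\mathrm{N}v\cdot\omega_p(v)$. Finitely many $v$ generate $\mC$ topologically, so the quotient is finite over $A$. The Eisenstein locus is the image of its spectrum.
\end{proof}

\section{De Rham points in one-parameter families}\label{sectionlocal}

This section is purely local. Its purpose is to show that de Rham points of unbounded conductor force the weights of a family to move through de Rham points.

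\begin{thm}\label{local}
Let $A$ be a complete noetherian local $\Oo$-algebra with finite residue field, which is a domain of dimension two and characteristic zero. Suppose that $A$ carries a continuous two-dimensional pseudorepresentation of $G_{\bfQ_p}$ with determinant valued in $\Oo^\times$. Let $k\geq1$, and suppose that there are points $y_n\in\Spec A(\Qpb)$ such that
\begin{itemize}
\item[(a)] $\rho_n:=\rho_{y_n}$ is irreducible and regular of gap $k$;
\item[(b)] $m_n:=m(\rho_n)\to\infty$;
\item[(c)] $[E(y_n):E]\ll m_n$.
\end{itemize}
Then there are points $y\in\Spec A(\Qpb)$ for which $\rho_y$ is regular of arbitrarily large gap.
\end{thm}

We pass to subsequences freely. Fix data as in Lemma \ref{types}. By (D1) and rescaling, we may assume that $D(\chi_z)$ and $D(\chi'_z)$ are defined for $|z-1|^2\leq|T|<1$ over a boundary annulus with coordinate $z-1$. Vector bundles on a closed annulus over $\bfF((x))$ are free, and a basis at $y_\infty$ spreads out. So we may fix bases of both modules on $|z-1|^2\leq|T|\leq|z-1|^{1/2}$. We denote their cocycles by $c_\chi$ and $c_{\chi'}$.

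\subsection{Exponents}
Let $\mA$ be a boundary annulus and let $u\in x^d\Oo[[x]]^\times$ with $d\geq1$. Put
$$z=1+u,\qquad w=(Z-z)/u^{p^2}.$$
After shrinking $\mA$, on the disc $|Z-z|<|u|$ we have
\begin{equation}\label{move}
|\gamma w-w|=|u|^{p^3-p^2}\leq|x|^4.
\end{equation}
Fix a classical point $y$ and a disc $|w-\alpha|\leq r$, with $|\alpha|\leq1$ and $|x|\leq r<1$. It is stable under $\gamma$. Let $\Omega$ be the set of zeros of $t$ in it, that is, of points $Z\in\mu_{p^\infty}$.

\begin{lemma}\label{orbit}
If $\Omega$ is non-empty, it is a single $\Gamma_K$-orbit, its diameter in the coordinate $w$ is at most $|x|^4$, and $\#\Omega$ is a power of $p$ with $\#\Omega\asymp N$. The supremum of $|t|$ on the disc is $\asymp N$. In particular, if $\alpha=0$ and $\Omega$ is empty, then $|\log z(y)|\asymp N$.
\end{lemma}

\begin{proof}
Each $\zeta\in\Omega$ has $|\zeta-1|=|u|$, hence order $p^m\asymp N$. Two such roots at distance less than $|u|^{p^2}$ differ by an element of $\mu_{p^{m-3}}$, and $\zeta\mu_{p^{m-3}}$ is the orbit of $\zeta$. The supremum of $|t|$ on $|T|\leq|u|$ is $\max_ip^i|u|^{p^i}\asymp N$, and $t$ has $O(N)$ zeros there. Passing to our disc shrinks the radius by a factor $|x|^{O(1)}$. It therefore shrinks the supremum by at most a factor $|x|^{O(N)}\asymp1$.
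\end{proof}

Suppose that $t$ has no zero on the circle $|w-\alpha|=r$. For a function $c$ on this circle with $|c-1|<1$ we define its \emph{exponent}
$$\ex(c)=\frac{1}{\log(1+p^3)}\res\Bigl(\log c\cdot\frac{dt}{t}\Bigr),$$
where $\res$ is the residue on the circle. Both $\res$ and $dt/t$ are invariant under $\gamma$.

\begin{lemma}\label{exponent}
\begin{itemize}
\item[(i)] One has $|\ex(c)|\ll\|\log c\|/N$.
\item[(ii)] If $f$ is a unit on the circle, then $\ex(\gamma f/f)$ is the degree of $f$, an integer.
\item[(iii)] Let $c$ be the cocycle of a rank one module on the whole disc, of weight $s$ on $\Omega$. Then $\ex(c)=\#\Omega\cdot s$. If the module is given only on an annulus with $\Omega$ in its interior, then the exponent on the outer circle minus that on the inner circle is $\#\Omega\cdot s$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from Lemma \ref{orbit}. For (ii), write $f$ as a constant times $(w-\alpha)^jf_1$ with $|f_1-1|<1$. By invariance $\ex(\gamma f_1/f_1)=0$. The map $a\mapsto\ex(\gamma^a(w-\alpha)/(w-\alpha))$ is a continuous homomorphism on $\bfZ_p$, and its derivative at $0$ is $\res(dw/(w-\alpha))=1$.

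For (iii), the residue in question is $\sum_{\zeta\in\Omega}\log c(\zeta)$. This is the logarithm of the scalar by which $\gamma^{\#\Omega}$ acts on the fibre at a point of $\Omega$.
\end{proof}

\subsection{Invertibility of $\gamma-1$}
Let $\fg$ be the Gauss point of the disc $|w|\leq1$ above $y_\infty$. Its completed residue field is $\mH=\bfF(w)((x))$. For $e$ large let $\mU_e$ be the $\gamma$-stable affinoid defined by
$$|\varpi|\leq|x|^e,\qquad|w|\leq|x|^{-1/e},\qquad|w-\alpha|\geq|x|^{1/e}\ \text{ whenever }\alpha^{p^{e!}}=\alpha.$$
We use supremum norms, measured in powers of $|x|$. The Berkovich spectra of the $\mU_e$ are compact and decrease to $\{\fg\}$. Consequently, an inequality $|f(\fg)|<|x|^M$ holds on all of $\mU_e$ once $e$ is large.

\begin{prop}\label{invert}
Let $c$ be one of $c_\chi$, $c_\chi/c_{\chi'}$, $c_{\chi'}/c_\chi$. There is an integer $C$ such that, for all large $e$, the operator $c\gamma-1$ has an inverse of norm at most $|x|^{-C}$ on $\Oo(\mU_e)$. In every classical fibre of $\mU_e$, the same is true on the completed residue field of the Gauss point and on each closed annulus contained in $|x|^{1/e}\leq|w|<1$ and centred at $0$.
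\end{prop}

\begin{proof}
We first show that $c\gamma-1$ is bounded below on $\mH$. Suppose that $f\in\mH^\times$ and that $c'=c\,\gamma f/f$ satisfies $|c'-1|<|x|^M$. We may take $f$ to be a rational function and lift it to a unit on some $\mU_e$, on which the same inequality holds.

Choose a Teichm\"uller unit $\alpha$ with $\alpha^{p^{e!}}\neq\alpha$. For $\zeta\in\mu_{p^\infty}$ of large order, choose a classical $y$ with $u+\alpha u^{p^2}=\zeta-1$. Then $\zeta$ has coordinate $w=\alpha$, and the disc $|w-\alpha|\leq|x|$ lies in the fibre of $\mU_e$ at $y$. Let $s$ be the weight of the module at $\zeta$. Parts (i) and (iii) of Lemma \ref{exponent} give
$$|s|\ll\|\log c'\|\leq\max_{i\geq1}\ i\,p^{-Mi/N}\ll N/M,$$
with constants independent of $f$ and $M$. On the other hand, every zero of $t$ in $|w|\leq1$ reduces to a point of $\ov\alpha+\bfF_p$, so there is none in $|w|<1$. By Lemmas \ref{types}(ii) and \ref{orbit} we get $|s|\asymp|\log z(y)|\asymp N$. Hence $M$ is bounded, and $|(c\gamma-1)f|\geq|x|^{C_0}|f|$ on $\mH$ for some $C_0$.

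Now let $q\geq C_0+2$ be a power of $p$. By \eqref{move}, $c\gamma-1$ acts on $\bfF(w)[x]/x^{C_0+2}$ linearly over $\bfF(w^q)[x]/x^{C_0+2}$, that is, by a $q\times q$ matrix. The lower bound shows that its elementary divisors divide $x^{C_0}$. So there is a linear operator $S$ with
$$S(c\gamma-1)\equiv(c\gamma-1)S\equiv x^{C_0}\pmod{x^{C_0+2}}.$$
Every such linear operator has the form $S=\sum_{i<q}s_i\partial^{[i]}$, where the $\partial^{[i]}$ are the divided derivatives in $w$. Lift the $s_i$ to functions near $\fg$.

On $\mU_e$, and on each of the other domains in the statement, $\|\partial^{[i]}\|\leq|x|^{-i/e}$. Hence $\|S\|\leq|x|^{-1}$ for large $e$. In the expansion $\gamma=\sum(\gamma w-w)^i\partial^{[i]}$, let $\gamma_0$ be the sum of the terms with $i\leq C_0$. Then $\|\gamma-\gamma_0\|\leq|x|^{3C_0+3}$. The operators
$$x^{-C_0}S(c\gamma_0-1)-1\qquad\text{and}\qquad x^{-C_0}(c\gamma_0-1)S-1$$
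are differential operators of finite order and have norm at most $|x|^2$ on $\mH$. So their coefficients have absolute value at most $|x|^2$ at $\fg$. For large $e$ they therefore have norm at most $|x|$ on all our domains. The proposition follows with $C=C_0+1$.
\end{proof}

The conclusion persists if $c$ is changed by a function of norm less than $|x|^C$.

\subsection{Passage to the boundary}
We now move the points $y_n$ to a boundary annulus on which the roots of unity $\xi_n$ are approximately the values of one function $z$.

\begin{lemma}\label{ratio}
Let $R$ and $\rho$ be as in \textup{(D1)}, with pseudo-uniformizer $x_0$. Suppose that $\rho$ specializes to $\rho_n|_{G_K}$ at points $y_n$. Then $v(x_0(y_n))\ll1/m_n$.
\end{lemma}

\begin{proof}
Choose generators $f_i$ of $D(\rho)$ on $|x_0|^b\leq|T|\leq|x_0|^{b/p}$. By continuity, there is $h$ with $(\gamma^{p^h}-1)f_i=\sum_ja_{ij}f_j$ and $|a_{ij}|\leq|x_0|$. Pulling back by powers of $\varphi$ gives generators with the same property near every point of $|x_0|^b\leq|T|<1$.

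If $|\xi_n-1|<|x_0(y_n)|^b$, there is nothing to prove. Otherwise, consider the Gauss point of the disc $|Z-\xi_n|\leq|\xi_n-1|^{p^2}$ and project the generators to $D(\chi_{\xi_n})$ by (D4). A projection $f\neq0$ of largest absolute value satisfies
$$|((c_\chi\gamma)^{p^h}-1)f|\leq|x_0(y_n)|\,|f|.$$
We have $(c_\chi\gamma)^{p^h}-1\equiv(c_\chi\gamma-1)^{p^h}$ modulo $p$. Proposition \ref{invert}, applied with $u=x$ at the point $\xi_n-1$, gives $\max(|x_0(y_n)|,|p|)\geq|\xi_n-1|^{Cp^h}$. This proves the lemma.
\end{proof}

Replacing $A$ by its normalization in a finite extension of its fraction field does not affect Theorem \ref{local}. The generic pseudorepresentation is absolutely irreducible by (a). So we may assume that $A$ is normal and that the pseudorepresentation comes from a representation $\rho$ on a reflexive $A$-module, which is locally free away from the closed point. By Epp's theorem \cite{Epp}, after enlarging $E$ and normalizing again, $A/\varpi$ is reduced. Choose $x_0$ in the maximal ideal whose order on each branch of $A/\varpi$ is prime to $p$. Then $A$ is finite and flat over $\Oo[[x_0]]$.

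Apply Lemma \ref{ratio} to the regions $|x_0|\leq|\varpi|$ and $|\varpi|\leq|x_0|$. The first contains only finitely many $y_n$, and on the second $v(x_0(y_n))\ll1/m_n$. Together with (c), this gives
\begin{equation}\label{size}
v(x_0(y_n))\asymp1/m_n\asymp v(\xi_n-1).
\end{equation}
The ring of germs of functions at the point $y_\infty$ of the $x_0$-annulus is a henselian discrete valuation ring with residue field $\bfF((x_0))$. Over it $A$ becomes finite \'etale, with tamely ramified residue extensions. After an unramified extension of $E$ it is therefore a product of rings obtained by adjoining roots of $x_0$. Replacing $x_0$ by such a root, we may assume that the $y_n$ lie on a boundary annulus with coordinate $x_0$, over which $\rho$ is free.

By \eqref{size} and rescaling $\ell$, we may also assume that $D(\rho)$ is defined and free on a relative annulus $|x_0|^{b_1}\leq|T|\leq|x_0|^{b_2}$ whose fibre at $y_n$ contains the circle $|T|=|\xi_n-1|$. We fix a basis and write $Q$ for the matrix of $\gamma$.

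Put $E_n=E(y_n,\xi_n)$. By (c), the degree $[E_n:E(\xi_n)]$ is bounded. After an unramified extension of $E$, each $E_n/E$ is totally ramified. A uniformizer $\varpi_n$ of $E_n$ identifies $\Oo_{E_n}/\varpi$ with $\bfF[x]/x^{[E_n:E]}$. By \eqref{size}, the elements $x_0(y_n)$ and $\xi_n-1$ have bounded order in $\varpi_n$. Along a subsequence their expansions thus converge to non-zero elements of $x\bfF[[x]]$. Lift these limits to series $x_0(x),u(x)\in\Oo[[x]]$, each a power of $x$ times a unit, and let $\mA$ be a boundary annulus with coordinate $x$.

Write $a_n\approx b_n$ if $v(a_n-b_n)/v(\varpi_n)\to\infty$. The equation $x_0(x)=x_0(y_n)$ has bounded Weierstrass degree, and $\varpi_n$ is an approximate root. So it has a root $\approx\varpi_n$, of bounded degree over $E_n$. From now on $y_n$ denotes this point of $\mA$, and $D$ denotes the pull-back of $D(\rho)$ to $\mA$. With $z=1+u$ we have
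\begin{equation}\label{approx}
x(y_n)\approx\varpi_n,\qquad z(y_n)\approx\xi_n,\qquad[E_n(y_n):E(\xi_n)]\ll1.
\end{equation}
In the fibre at $y_n$, each zero of $t$ in $|w|\leq|x|^{-1/e}$ lies within $|x|$ of an integer. So the fibre of $\mU_e$ at $y_n$ contains no zero of $t$, and (D4) is an isomorphism there.

\subsection{Splitting near the Gauss point}

\begin{prop}\label{split}
For $e$ large there is a $\Gamma_K$-stable decomposition $D=L_1\oplus L_2$ on $\mU_e$ into free modules of rank one. For $n$ large, its fibre at $y_n$ is the decomposition given by \textup{(D4)}.
\end{prop}

\begin{proof}
Take $C$ as in Proposition \ref{invert}, and so large that $|Q|\leq|x|^{-C}$. Let $\mH_n$ be the completion of $E_n(w)$ for the Gauss norm, where for the moment $w=(Z-\xi_n)/(\xi_n-1)^{p^2}$. By (D4), there are vectors $v_1,v_2\in\mH_n^2$ of norm one with
$$Q\gamma(v_1)=c_\chi v_1,\qquad Q\gamma(v_2)=c_{\chi'}v_2.$$
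Here $Q$ is evaluated at $y_n$ and the cocycles at $\xi_n$. We claim that $|\det(v_1,v_2)|\geq|x|^{2C}$ for large $n$. Otherwise $|v_2-fv_1|<|x|^{2C}$ for some $f$ with $|f|=1$. Applying $Q\gamma$ gives $|c_\chi\gamma f-c_{\chi'}f|<|x|^C$, which contradicts Proposition \ref{invert} and \eqref{approx}.

Given $M$, for $n$ large the ring of integers of $\mH_n$ modulo $\varpi_n^M$ is $\bfF(w)[x]/x^M$. This identification respects $\gamma$, $x^CQ$, $c_\chi$ and $c_{\chi'}$. Use it for one large $M$ and one large $n$, and lift $v_1,v_2$ to vectors of functions near $\fg$. By the claim, they form a basis of $D$ in which the matrix $\left(\begin{smallmatrix}\alpha&\beta\\\delta&\eta\end{smallmatrix}\right)$ of $\gamma$ differs from $\mathrm{diag}(c_\chi,c_{\chi'})$ by less than $|x|^{2C}$. This holds at $\fg$, hence on $\mU_e$ for $e$ large.

The line spanned by $(1,h)$ is stable if $\delta+\eta\,\gamma h=h(\alpha+\beta\,\gamma h)$. This equation has the form $((c_{\chi'}/c_\chi)\gamma-1)h=\Theta(h)$, where $\Theta$ has norm and Lipschitz constant at most $|x|^{2C}$ on the unit ball. By Proposition \ref{invert} and the contraction principle it has a solution with $|h|\leq|x|^C$. This defines $L_1$, and $L_2$ is obtained in the same way. Their cocycles $c_1,c_2$ are within $|x|^{2C}$ of $c_\chi,c_{\chi'}$.

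At the Gauss point of the fibre at $y_n$, with $n$ large, Proposition \ref{invert} shows that every equivariant map $D(\chi_{\xi_n})\to L_2$ or $D(\chi'_{\xi_n})\to L_1$ vanishes. So the two decompositions agree at that point, hence on the connected fibre.
\end{proof}

Fix such an $e$ and put $\epsilon=1/(5e)$. From now on we shrink $\mA$ without changing the conditions on $w$. Put
$$c=c_1/c_2,\qquad c_0=c_\chi/c_{\chi'},\qquad\mW=\{|x|^{4\epsilon}\leq|w|\leq|x|^{2\epsilon}\}.$$
Let $c_0^{(n)}$ be the cocycle of $D(\chi_{\xi_n}/\chi'_{\xi_n})$. By Proposition \ref{split}, on the annulus $|x|^{5\epsilon}\leq|w|\leq|x|^\epsilon$ above $y_n$ we have
\begin{equation}\label{jn}
c=c_0^{(n)}\cdot\gamma(w^{j_n}f_n)/(w^{j_n}f_n),
\end{equation}
where $j_n\in\bfZ$ and $f_n=1+\sum_{i\neq0}a_{n,i}w^i$ satisfies $|f_n-1|<1$.

\begin{lemma}\label{limit}
There is $j\in\bfZ_p$ such that, for every classical $y$ and every circle $|w|=r$ in the fibre of $\mW$ on which $t$ has no zero,
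$$\ex(c)=j+\ex(c_0)+O(1/N).$$
\end{lemma}

\begin{proof}
Fix a non-principal ultrafilter and let $j=\lim j_n\in\bfZ_p$. Consider the sequences $(a_n)$ in $\bfC_p$ for which $v(a_n)/v(\varpi_n)$ is bounded below, modulo those for which it tends to $\infty$ along the ultrafilter. They form a complete valued field $\mathbf K\supset\bfF((x))$.

On $\mW$ we have $|a_{n,i}w^i|\leq|x|^{|i|\epsilon}$. So the $f_n$ have a coefficientwise limit $f$ over $\mathbf K$ that satisfies the same bounds. By \eqref{approx}, equation \eqref{jn} becomes
$$c\,f=c_0\,(\gamma w/w)^j\,\gamma f$$
on the fibre of $\mW$ at $y_\infty$. This equation is linear in $f$ with coefficients over $\bfF((x))$. Since $\bfF((x))$ is spherically complete, there is a linear projection $\mathbf K\to\bfF((x))$ of norm one. Applying it to the coefficients, we may assume that $f$ is defined over $\bfF((x))$.

Lift $f$ to $\mW$ using Teichm\"uller representatives, which preserves the bounds. Then
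$$c=c_0\,(\gamma w/w)^j\,(\gamma f/f)\cdot c'\qquad\text{with }c'\in1+\varpi\Oo(\mW).$$
After shrinking $\mA$ we have $|c'-1|\leq|\varpi|^{1/2}$, so $\log c'$ is bounded independently of $y$. Now apply parts (i) and (ii) of Lemma \ref{exponent}.
\end{proof}

\subsection{Constancy of the exponent}
We now work on the rigid annulus. Let $\mS$ be the set of $y$ for which $t$ has no zero in $|w|\leq|x|^{4\epsilon}$. Let $\mB$ be the set of $y$ for which $t$ has a zero in $|w|\leq|x|^{3\epsilon}$, and let $\Omega$ be the set of these zeros.

The set $\mB$ is the preimage under $z$ of a union of closed discs around roots of unity. Thus it is a locally finite disjoint union of closed discs $B$, on each of which $N$ and $\Omega$ are constant. The set $\mS$ is obtained from the annulus by removing finitely many strictly smaller closed discs from each $B$. In particular $\mS$ is connected, and $\mS$ and $\mB$ cover the annulus. By \eqref{approx}, $y_n\in\mB$ for large $n$.

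Let $\nu_-$ be the exponent of $c$ on the circle $|w|=|x|^{4\epsilon}$, and let $\nu_+$ be its exponent on $|w|=|x|^{2\epsilon}$. These are analytic functions on $\mS$ and on $\mB$ respectively. The module with cocycle $c_0$ is defined on the whole disc, so Lemmas \ref{exponent}(iii) and \ref{limit} give
\begin{equation}\label{nu}
\nu_-=j+O(1/N),\qquad\nu_+=j\pm2\kappa\,\#\Omega\log z+O(1/N).
\end{equation}
Let $\Delta$ be the discriminant of the Sen polynomial of $\rho$, an analytic function on the annulus. On $\mS\cap\mB$ the orbit $\Omega$ lies between the two circles. If $s$ is the weight of $L_1\otimes L_2^{-1}$ on $\Omega$, then
\begin{equation}\label{jump}
\nu_+-\nu_-=\#\Omega\cdot s,\qquad s^2=\Delta\qquad\text{on }\mS\cap\mB.
\end{equation}
Finally, $c_0^{(n)}$ has weight zero, so \eqref{jn} gives $\nu_+(y_n)=j_n$. Also $\Delta(y_n)=k^2$.

\begin{lemma}\label{kummer}
One has $j_n-j=O(1/N(y_n))$.
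\end{lemma}

\begin{proof}
By \eqref{nu}, $\log z(y_n)=\beta_n/\kappa+O(1)$, where $\beta_n=\pm(j_n-j)/(2\#\Omega)$ lies in $\bfQ_p$. We must show that $\beta_n$ is bounded. Fix $h$ so that $p^h/\kappa$, and $p^h$ times each error term, lie in the domain of the exponential. Then $p^h\beta_n/\kappa$ is the logarithm of a principal unit of $E_n(y_n)$.

If $|\beta_n|=p^i$ with $i\geq0$, it follows that $a=\exp(p^h/\kappa)\in E^\times$ is a $p^i$-th power in $E_n(y_n,\mu_{p^\infty})$. By \eqref{approx}, this field has bounded degree over $E(\mu_{p^\infty})$. But $a$ is a principal unit of infinite order, so by Kummer theory the degree of $a^{1/p^i}$ over $E(\mu_{p^\infty})$ tends to infinity with $i$. Hence $i$ is bounded.
\end{proof}

\begin{prop}\label{constant}
One has $(\nu_+-j)^2=(\#\Omega)^2\Delta$ on $\mB$.
\end{prop}

\begin{proof}
Define analytic functions
$$\Phi_-=4\kappa\,(\nu_--j)\log z\quad\text{on }\mS,\qquad\Phi_+=\frac{(\nu_+-j)^2-(\#\Omega)^2\Delta}{\#\Omega}\quad\text{on }\mB.$$
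On $\mS$ we have $|\log z|\asymp N$, so $\Phi_-$ is bounded by \eqref{nu}. On $\mS\cap\mB$, equations \eqref{nu} and \eqref{jump} give $s=\pm2\kappa\log z+O(1)$, and so
$$\Phi_+=(\nu_--j)\Bigl(2s+\frac{\nu_--j}{\#\Omega}\Bigr)=\pm\Phi_-\cdot(1+O(1/N)).$$
After shrinking $\mA$, the two functions therefore differ on $\mS\cap\mB$ by a unit of absolute value one.

Suppose that $\Phi_-\neq0$. Then the zeros of $\Phi_-$ and $\Phi_+$ fit together into a locally finite effective divisor on the annulus, which is defined over $E$. By \cite{Lazard} it is the divisor of an analytic function $\Phi$ over $E$.

On each disc $B$ the unit $\Phi_+/\Phi$ has constant absolute value. So the unit $\Phi_-/\Phi$ on $\mS$ has degree zero around each of the removed discs. Its absolute value is therefore a constant times a fixed power of $|x|$. Since $|x|\asymp1$ on the annulus, we obtain
$$|\Phi|\asymp|\Phi_-|\ \text{ on }\mS,\qquad|\Phi|\asymp|\Phi_+|\ \text{ on }\mB.$$
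Thus $\Phi$ is bounded on $\mS$, and by the maximum principle it is bounded everywhere. By \eqref{bounded}, $|\Phi_+(y_n)|\gg1$. However, Lemma \ref{kummer} gives
$$\Phi_+(y_n)=(j_n-j)^2/\#\Omega-\#\Omega\cdot k^2=O(1/N(y_n)).$$
This contradiction shows that $\Phi_-=0$, and hence that $\Phi_+=0$.
\end{proof}

\subsection{Extension across the disc}
Fix a large $n$ and let $B$ be the disc of $\mB$ containing $y_n$. By Proposition \ref{constant}, the function
\begin{equation}\label{defs}
s=(\nu_+-j)/\#\Omega
\end{equation}
is an analytic square root of $\Delta$ on all of $B$. Exchanging the two characters if necessary, we may assume that $s(y_n)=k$. The function $s$ is not constant, because $|s|\asymp N$ on $\mS\cap B$. So every neighbourhood of $y_n$ contains points $y$ with
\begin{equation}\label{newweight}
s(y)=k+2p^i,\qquad i\text{ arbitrarily large}.
\end{equation}
The determinant is constant, so $\rho_y$ has integer Sen weights at these points. We will show that, for a suitable $n$, those close to $y_n$ are de Rham.

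Let $\bfD$ be the disc $|w|\leq|x|^{2\epsilon}$ and $\bfW$ the annulus $|x|^{3\epsilon}\leq|w|\leq|x|^{2\epsilon}$ above $y_n$. As subsets of the $Z$-line, they do not change when $y_n$ is replaced by a nearby point. We extend scalars to a finite extension of $E$ over which $y_n$ is rational. Let $\ov L_1,\ov L_2\subset D(\rho_n)$ be the saturated $(\varphi,\Gamma_K)$-submodules given by (D4), and put
$$\mM=\Hom(\ov L_1,D(\rho_n)/\ov L_1).$$
By Proposition \ref{invert}, $\gamma-1$ is bijective on $\mM(\bfW)$. It is therefore injective on $\mM(\bfD)$.

\begin{lemma}\label{coker}
The cokernel of $\gamma-1$ on $\mM(\bfD)$ has dimension at most one.
\end{lemma}

\begin{proof}
In the Robba ring of $K$ one has $(t)=\prod_\sigma(t_\sigma)$, where $\sigma$ runs over the $[K:\bfQ_p]$ embeddings of $K$ and each ideal $(t_\sigma)$ is stable under $\varphi$ and $\Gamma_K$ \cite[\S6.2]{KPX}. Exactly one factor $t_{\sigma_0}$ has zeros in $\bfD$. Multiply $\mM$ by powers of the other $t_\sigma$ to obtain a module $\mM_0$ of weight zero at every $\sigma\neq\sigma_0$, and put $\mM_1=(t/t_{\sigma_0})\mM_0$. Both agree with $\mM$ on $\bfD$.

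Since $\chi'_{\xi_n}/\chi_{\xi_n}$ is non-trivial on $I_K$, both modules have $H^0=H^2=0$ in $(\varphi,\Gamma_K)$-cohomology. By the Euler characteristic formula \cite{Liu}, both have $\dim H^1=[K:\bfQ_p]$. The space $H^0(\mM_0/\mM_1)$ has dimension $[K:\bfQ_p]-1$. Hence the image of $H^1(\mM_1)\to H^1(\mM_0)$ is a line.

An element of the cokernel in the statement is an extension of $\Gamma_K$-modules of the trivial module by $\mM_1$ on $\bfD$. It splits uniquely on $\bfW$. Place this extension on $\bfD$ and its pull-backs on the pairwise disjoint sets $\varphi^{-i}(\bfD)$. Glue them, along the $\varphi^{-i}(\bfW)$, to the split extension on the rest of $|u|\leq|T|<1$. The result is an extension of $(\varphi,\Gamma_K)$-modules, which depends linearly on the given element. If its class in $H^1(\mM_0)$ vanishes, then by (D2) the splitting extends to $\bfD$, so the given element is zero. Thus the cokernel embeds in a line.
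\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Suppose first that, for infinitely many $n$, the lines $\ov L_1$ and $\ov L_2$ are transversal at $\Omega$. The group $\Gal(K(\mu_{p^\infty})/\bfQ_p)$ permutes the two lines and acts transitively on the zeros of $t$ of a given order. Using also $\varphi$, we see that the lines are transversal everywhere. So $\rho_n|_{G_K}$ is a sum of two characters. By \eqref{bounded}, applied to the entries of commutators, $\rho(G_K)$ is then commutative. At a point \eqref{newweight}, the restriction of $\rho_y$ to $G_K$ is a sum of characters with integer Sen weights, so $\rho_y$ is de Rham.

We may therefore choose $n$ such that $\ov L_1$ and $\ov L_2$ meet at $\Omega$. They then have the same weight there. Let $k_+>k_-$ be the weights of $\rho_n$. By (D3), the completion of $D(\rho_n)$ at a point of $\Omega$ has only one saturated stable line of weight $k_-$. So both lines have weight $k_+$, and $\mM$ has weight $-k\neq0$ on $\Omega$.

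Choose a basis of $D$ on $\bfD\times B'$, where $B'\subset B$ is a small disc around $y_n$, such that the first vector generates $\ov L_1$ at $y_n$. Let $\left(\begin{smallmatrix}\alpha&\beta\\\delta&\eta\end{smallmatrix}\right)$ be the matrix of $\gamma$.

We first work at $y_n$. There $\delta=0$, and $\gamma$ acts on $\mM$ as $a\gamma$ with $a=\eta/\alpha$. The line $\ov L_2$ is generically spanned by $(g,1)$, where $g$ is meromorphic on $\bfD$ with poles exactly at $\Omega$. Its stability means that $\beta=\eta g-\alpha\,\gamma g$. For every $h\in\Oo(\bfW)$ we get
$$(\beta/\alpha)\,\gamma h=g\cdot(a\gamma-1)h-(\gamma-1)(gh).$$
Taking residues on the boundary of $\bfD$ gives
\begin{equation}\label{pairing}
\res\Bigl(\frac\beta\alpha\,\gamma h\,\frac{dt}t\Bigr)=\res\Bigl(g\cdot(a\gamma-1)h\,\frac{dt}t\Bigr).
\end{equation}
Since $g$ has a pole, we can choose $f_0\in t\Oo(\bfD)$ with $\res(gf_0\,dt/t)\neq0$.

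This $f_0$ is not of the form $(a\gamma-1)h$ with $h\in\Oo(\bfD)$. Indeed, $a\gamma-1$ is injective on functions on $\Omega$, because the weight is not zero. So $h$ would vanish on $\Omega$, and the left side of \eqref{pairing} would be zero. By Lemma \ref{coker}, $f_0$ spans the cokernel of $a\gamma-1$.

We now let $y$ vary. By the implicit function theorem in the Banach space $\Oo(\bfD)$, after shrinking $B'$ there are $h\in\Oo(\bfD\times B')$ and $b\in\Oo(B')$, both vanishing at $y_n$, with
$$\frac{\delta+\eta\,\gamma h}{\alpha+\beta\,\gamma h}-h=bf_0.$$
Replace the first basis vector by $(1,h)$. In the new basis $\delta=\alpha bf_0$. We claim that $b=0$.

Suppose instead that $b$ has finite order $r\geq1$ at $y_n$, and compute modulo functions vanishing to order $r+1$ there. Let $h_1\in\Oo(\bfW)$ solve $(a\gamma-1)h_1=-f_0$. Over $\bfW$ the line $\ov L_1$ has a unique stable deformation, so $L_1$ is spanned by $(1,bh_1)$. In this basis its cocycle is $\alpha(1+b(\beta/\alpha)\gamma h_1)$. Now $L_1\otimes L_2^{-1}=L_1^{\otimes2}\otimes(\det D)^{-1}$, and a change of basis changes an exponent by a constant integer. Using \eqref{pairing}, we obtain
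$$\nu_+\equiv\text{const}+\ex\Bigl(\frac{\alpha^2}{\alpha\eta-\beta\delta}\Bigr)-\frac{2b}{\log(1+p^3)}\res\Bigl(gf_0\,\frac{dt}t\Bigr).$$

The matrix of $\gamma$ is triangular on $\Omega\times B'$, because $f_0$ vanishes on $\Omega$. So the weight on $\Omega$ of the cocycle $\alpha^2/(\alpha\eta-\beta\delta)$ is an analytic square root of $\Delta$ with value $k$ at $y_n$. It therefore equals $s$. By Lemma \ref{exponent}(iii), the middle term above is $\#\Omega\cdot s$. Comparing with \eqref{defs}, we find that $b$ is congruent to a constant, which is a contradiction.

Hence $b=0$. For every $y\in B'$ the fibre of $D$ on $\bfD$ thus has a stable line subbundle whose weight exceeds that of the quotient by $s(y)$. Take $y$ as in \eqref{newweight} and complete at a point of $\Omega$. On the module of homomorphisms from the quotient to the line, $\nabla$ has the non-zero eigenvalues $s(y),s(y)+1,\dots$, so it is bijective and the extension splits. By (D3), $\rho_y$ is regular of gap $k+2p^i$.
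\end{proof}

\section{Finiteness of cusp forms}\label{sectionglobal}

We now return to the notation of section \ref{cohomology} and deduce the main theorem.

\begin{thm}\label{main}
Let $F$ have a complex place and let $F_\fp=\bfQ_p$. For fixed $V$ and $\fN$, the cuspidal representations of $\GL_2(\bfA_F)$ of weight $V$ and conductor dividing $\fN\fp^\infty$ fall into finitely many classes under twisting by characters of finite order.
\end{thm}

We first translate Theorem \ref{local} into a statement about Banach representations. Let $\Pi$ be as in section \ref{banach}, and let a commutative $\Oo$-algebra $\bfT$ act on its unit ball by $G$-endomorphisms. Let $A$ be the image of $R\otimes\bfT$ in $\End_G(\Pi)$ and put $X=\Spec A[1/p]$. By (B1), $A$ acts faithfully on the finitely generated $R$-module $\Hom(P,M)$. So $A$ is finite over $R$, and each point $y\in X(\Qpb)$ has a non-zero eigenspace $\Pi[y]$. After extending scalars, this eigenspace contains an absolutely irreducible closed subrepresentation. The point $y$ determines a representation $\rho_y$ and a character $\lambda_y$ of $\bfT$. We call $y$ regular if $\rho_y$ is.

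\begin{prop}\label{curve}
Suppose that $M$ is torsion over $\Oo[[H_2]]$.
\begin{itemize}
\item[(i)] One has $\dim X\leq1$.
\item[(ii)] If $W$ is compatible, every $y$ occurring in $H^i(H_n,\Pi\otimes W)$ is regular of gap $\dim W$.
\item[(iii)] Let $X_0$ be an irreducible component of $X$ with infinitely many regular points. Then there are compatible $W$ of arbitrarily large dimension such that $(\Pi[y]\otimes W)^{H_n}\neq0$ for some $y\in X_0$ and some $n$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Compare \cite{Hu}. The ring $\Oo[[H_2]]$ has dimension $4$, so $M$ has dimension at most $3$. An injective endomorphism of a non-zero finitely generated module has cokernel of smaller dimension, by additivity of multiplicities.

Let $\fq_0\subsetneq\fq_1\subsetneq\fq_2$ be primes of $A$ not containing $p$. Starting from $\Hom(P,M)$, pass successively to the largest quotient that is a torsion-free $A/\fq_i$-module, for $i=0,1,2$. This gives non-zero quotients $M_0,M_1,M_2$ of $M$. An element of $\fq_{i+1}\setminus\fq_i$ is injective on $M_i$ and kills $M_{i+1}$. So $M_2$ has dimension at most $1$, and since it is $\Oo$-torsion-free it has finite rank. Its dual is a finite-dimensional representation of $G$, whose constituents are characters $\delta\circ\det$ with $\delta^2=\omega_p$. There are finitely many such characters, hence finitely many possible $\fq_2$. A component of $X$ of dimension at least two would give infinitely many.

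(ii) By (B1), $M$ has a resolution by finite sums of copies of $P$, and this resolution computes the dual of $H^i(H_n,\Pi\otimes W)$. Let $W_\Oo$ be an $H_n$-stable lattice in $W$. The $R$-module $(P\otimes W_\Oo^\vee)_{H_n}$ is finitely generated by Nakayama's lemma, because $P$ modulo the radical of $R$ has finite length. The image of $y$ lies in its support. So the Banach representation dual to the fibre of $P$ at this point acquires smooth vectors after tensoring with $W$. It has finite length, so the same holds for one of its irreducible subquotients. Now apply (B2).

(iii) By (i), $X_0$ is a curve. The locus where $\rho_y$ is reducible is closed, so it is finite or all of $X_0$.

Suppose that it is finite. By (B2), it suffices to find regular points of $X_0$ with unbounded gaps. We may assume that infinitely many irreducible regular points $y$ have the same gap $k$. Let $W$ be the compatible representation of dimension $k$. For each of these points, $\Pi[y]\otimes W$ contains an infinite-dimensional smooth representation with the type of $\rho_y$ and with a fixed central character. By the description of types in Lemma \ref{types}, it has invariants under the principal congruence subgroup of some level $p^n\asymp m(\rho_y)$. These invariants have dimension $\gg p^n$ \cite{Casselman}.

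The conjugates of $y$ over $E$ have linearly independent eigenspaces. So \eqref{harris} gives
$$[E(y):E]\cdot p^n\ll\dim(\Pi\otimes W)^{H_n}\ll p^{2n}.$$
Hence $[E(y):E]\ll m(\rho_y)$. Each space $(\Pi\otimes W)^{H_n}$ is finite-dimensional, so $m(\rho_y)$ is unbounded. Theorem \ref{local}, applied to the quotient of $A$ that defines $X_0$, gives the required points.

Suppose now that $\rho_y$ is reducible on all of $X_0$. By (B2), for all but finitely many $y$ the space $\Pi[y]$ contains an irreducible principal series $\Ind\delta_y$. Let $A'$ be the closed algebra of endomorphisms of $\Ord\Pi$ generated by $A$ and the diagonal torus. The central character is fixed, so by (B3) $A'$ is finite over $\Oo[[\bfZ_p^\times]]$. The closure of the points $(y,\delta_y)$ in $\Spec A'[1/p]$ contains a curve lying over $X_0$, and this curve surjects onto a component of $\Spec\Oo[[\bfZ_p^\times]][1/p]$. That component contains locally algebraic characters of every integer weight. For weights of the appropriate sign and of large absolute value, $\Ind\delta$ is irreducible and has locally algebraic vectors with algebraic part of large dimension. By (B3) it embeds in the corresponding $\Pi[y]$.
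\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that there are infinitely many classes. The central characters of our representations differ by finite order characters of the ray class group of conductor $\fN\fp^\infty$, and among these characters the squares have finite index. After twisting, infinitely many of the representations therefore have the same central character $\omega$ and have invariants under one group $U^\fp$ as in section \ref{cohomology}.

Let $X_j$ be the space attached to $\Pi_j$ and $\bfT$. Let $\Sigma_j\subset X_j$ be the set of regular points $y$ for which $\lambda_y$ is not Eisenstein. The eigenvalues of each of our representations occur in the abutment of \eqref{ss} for $W=V_{\tau_0}$ and some $n$, hence in some term $E_2^{i,j}$. By Proposition \ref{curve}(ii) and Lemma \ref{eis}(i), they come from a point of $\Sigma_j$. Strong multiplicity one now shows that some $\Sigma_j$ is infinite. Take the least such $j$.

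Let $X_0$ be a component of $X_j$ that contains infinitely many points of $\Sigma_j$. It is a curve, so by Lemma \ref{eis}(iii) it has only finitely many Eisenstein points. By parts (ii) and (iii) of Proposition \ref{curve}, we can find $y\in\Sigma_j$, a compatible $W$ and an integer $n$ with
$$(\Pi_j[y]\otimes W)^{H_n}\neq0,$$
and with $\dim W$ as large as we wish. We take $\dim W$ larger than $\dim V_{\ov\tau_0}$ and larger than the gap of every point of the finite set $\bigcup_{j'<j}\Sigma_{j'}$.

Localize \eqref{ss} at $\lambda_y$. By Proposition \ref{curve}(ii), all terms $E_2^{i,j'}$ with $j'<j$ vanish. So the non-zero term $E_2^{0,j}$ survives, and $\lambda_y$ occurs in $H^j(Y_n,V^0\otimes W)$. By Lemma \ref{eis}(ii) it is Eisenstein, a contradiction.
\end{proof}

\section{Level raising and Betti numbers}\label{sectionlevel}

We end with the consequences of Theorem \ref{main} for the two questions raised in the introduction. Over an imaginary quadratic field, weight $k\geq2$ means $V=\Sym^{k-2}\otimes\ov{\Sym}{}^{k-2}$.

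\begin{cor}\label{newforms}
Let $F$ be imaginary quadratic, let $\fp\nmid\fN$ be any prime, and let $k\geq2$. The Bianchi newforms of weight $k$ and level dividing $\fN\fp^\infty$ fall into finitely many twist classes if and only if $\fp$ is split. If $\fp$ is split, then for all large $n$ there is no newform of weight $k$ on $\Gamma_0(\fN\fp^n)$, and $\dim S_k(\Gamma_0(\fN\fp^n))=an+b$ with $a,b$ independent of $n$.
\end{cor}

\begin{proof}
Let $\fp$ be split, so that Theorem \ref{main} applies. Two forms in one twist class with the same central character differ by a quadratic character unramified outside $\fN\fp$, and there are finitely many of these. So the groups $\Gamma_0(\fN\fp^n)$ together carry only finitely many newforms. The number of oldforms attached to each is eventually linear in $n$.

Let $\fp$ be inert or ramified. For large $n$ and each primitive character $\chi$ modulo $p^n$ with $\chi(-1)=(-1)^k$, there is a classical newform of weight $k$, level $p^n$ and character $\chi$. Its component at $p$ is a principal series whose two characters have ratio $\chi$ on $\bfZ_p^\times$. Its base change to $F$ is cuspidal and unramified outside $\fp$. The order of the ratio on $\Oo_{F,\fp}^\times$ tends to infinity with $n$, so these forms lie in infinitely many twist classes.
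\end{proof}

Thus at a split prime, once $n$ is large, no Bianchi form can be raised to level $\Gamma_0(\fN\fp^n)$ in characteristic zero and weight $k$. This is so for every residue characteristic of the congruence and under every local condition at $\fp$.

\begin{cor}\label{betti}
Let $F$ have exactly one complex place, and let $\mathcal D$ be a quaternion algebra over $F$ ramified at all real places. Let $\Gamma$ be a congruence subgroup of its norm one group $\mathcal D^1$, and let $F_\fp=\bfQ_p$. Let $V$ be trivial, or let $F$ be imaginary quadratic and $V$ be of any weight $k\geq2$.
\begin{itemize}
\item[(i)] If $\mathcal D$ is split at $\fp$, then either $H^1_{\rm cusp}(\Gamma(\fp^n),V)=0$ for all $n$, or
$$\dim H^1_{\rm cusp}(\Gamma(\fp^n),V)\asymp p^n\asymp[\Gamma:\Gamma(\fp^n)]^{1/3}\qquad(n\to\infty).$$
\item[(ii)] If $\mathcal D$ is ramified at $\fp$, this dimension is eventually constant.
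\end{itemize}
\end{cor}

\begin{proof}
Write $U(\fM)$ for the adelic principal congruence subgroup of $\mathcal D^\times$ of level $\fM$. Choose $\fN_0$ prime to $\fp$ with $\Gamma(\fp^n)\supset\mathcal D^1\cap U(\fN_0\fp^n)$ for large $n$. By Chevalley's theorem \cite{Chevalley}, there is a multiple $\fN$ of $\fN_0$, prime to $\fp$, such that every unit congruent to $1$ modulo $\fN$ is the square of a unit congruent to $1$ modulo $\fN_0\fp^2$. Then $\mathcal D^\times\cap U(\fN\fp^{n+1})\subset F^\times\Gamma(\fp^n)$. So the cohomology of $\Gamma(\fp^n)$ embeds in that of one component of the adelic quotient of level $U(\fN\fp^{n+1})$.

By Theorem \ref{main} and the Jacquet--Langlands correspondence, the cuspidal representations that contribute there are twists $\pi_i\otimes\eta$ of finitely many $\pi_i$, which do not depend on $n$. Comparing central characters, we see that the conductor of $\eta$ divides $\fN'\fp^{n+2}$ for a fixed $\fN'$. Twisting does not change the restriction of an automorphic form to $\mathcal D^1$. Hence
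$$\dim H^1_{\rm cusp}(\Gamma(\fp^n),V)\ll\sum_i\dim\pi_{i,f}^{U(\fN'\fp^{n+2})}.$$

In case (ii) the components $\pi_{i,\fp}$ are finite-dimensional. So the left side is bounded, and it is non-decreasing in $n$. In case (i) the right side is $\ll p^n$ \cite{Casselman}. If the cohomology is non-zero at some level, its translates under $\SL_2(\bfQ_p)$ give the lower bound $\gg p^n$, as in \cite[\S3]{CE}.
\end{proof}

\begin{rem}
The proof uses compactness and gives no bound for the last level at which a newform occurs. It also keeps $\fp$ fixed, so it does not decide for which primes $\fp$ a given form of level $\fN$ can be raised to level $\fN\fp$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AIP} F. Andreatta, A. Iovita and V. Pilloni, \emph{Le halo spectral}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018).

\bibitem{Bellovin} R. Bellovin, \emph{Galois representations over pseudorigid spaces}, J. Th\'eor. Nombres Bordeaux \textbf{35} (2023); arXiv:2002.06687.

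\bibitem{Berger} L. Berger, \emph{Repr\'esentations $p$-adiques et \'equations diff\'erentielles}, Invent. Math. \textbf{148} (2002).

\bibitem{BC} L. Berger and P. Colmez, \emph{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque \textbf{319} (2008).

\bibitem{BE} N. Boston and J. Ellenberg, \emph{Pro-$p$ groups and towers of rational homology spheres}, Geom. Topol. \textbf{10} (2006).

\bibitem{CD} F. Calegari and N. Dunfield, \emph{Automorphic forms and rational homology $3$-spheres}, Geom. Topol. \textbf{10} (2006).

\bibitem{CE} F. Calegari and M. Emerton, \emph{Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms}, Ann. of Math. \textbf{170} (2009); arXiv:0704.0662.

\bibitem{CM} F. Calegari and B. Mazur, \emph{Nearly ordinary Galois deformations over arbitrary number fields}, J. Inst. Math. Jussieu \textbf{8} (2009).

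\bibitem{CV} F. Calegari and A. Venkatesh, \emph{A torsion Jacquet--Langlands correspondence}, Ast\'erisque \textbf{409} (2019).

\bibitem{Casselman} W. Casselman, \emph{The restriction of a representation of $\GL_2(k)$ to $\GL_2(\mathfrak o)$}, Math. Ann. \textbf{206} (1973).

\bibitem{Chevalley} C. Chevalley, \emph{Deux th\'eor\`emes d'arithm\'etique}, J. Math. Soc. Japan \textbf{3} (1951).

\bibitem{ChM} G. Christol and Z. Mebkhout, \emph{Sur le th\'eor\`eme de l'indice des \'equations diff\'erentielles $p$-adiques II}, Ann. of Math. \textbf{146} (1997).

\bibitem{Colmez} P. Colmez, \emph{Repr\'esentations de $\GL_2(\bfQ_p)$ et $(\varphi,\Gamma)$-modules}, Ast\'erisque \textbf{330} (2010).

\bibitem{CDP} P. Colmez, G. Dospinescu and V. Pa\v{s}k\=unas, \emph{The $p$-adic local Langlands correspondence for $\GL_2(\bfQ_p)$}, Camb. J. Math. \textbf{2} (2014).

\bibitem{Diamond} F. Diamond, \emph{Congruence primes for cusp forms of weight $k\geq2$}, Ast\'erisque \textbf{196--197} (1991).

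\bibitem{Emerton} M. Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. \textbf{164} (2006).

\bibitem{EmertonOrd} M. Emerton, \emph{Ordinary parts of admissible representations of $p$-adic reductive groups I}, Ast\'erisque \textbf{331} (2010).

\bibitem{EP} M. Emerton and V. Pa\v{s}k\=unas, \emph{On the effaceability of certain $\delta$-functors}, Ast\'erisque \textbf{331} (2010).

\bibitem{Epp} H. Epp, \emph{Eliminating wild ramification}, Invent. Math. \textbf{19} (1973).

\bibitem{Harder} G. Harder, \emph{Eisenstein cohomology of arithmetic groups. The case $\GL_2$}, Invent. Math. \textbf{89} (1987).

\bibitem{Henniart} G. Henniart, \emph{Repr\'esentations $\ell$-adiques ab\'eliennes}, S\'eminaire de Th\'eorie des Nombres, Paris 1980--81, Progr. Math. \textbf{22}, Birkh\"auser, 1982.

\bibitem{Hida} H. Hida, \emph{$p$-adic ordinary Hecke algebras for $\GL(2)$}, Ann. Inst. Fourier \textbf{44} (1994).

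\bibitem{Hu} Y. Hu, \emph{Multiplicities of cohomological automorphic forms on $\GL_2$ and mod $p$ representations of $\GL_2(\bfQ_p)$}, J. Eur. Math. Soc. \textbf{23} (2021); arXiv:1801.10074.

\bibitem{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic forms II}, Amer. J. Math. \textbf{103} (1981).

\bibitem{KPX} K. Kedlaya, J. Pottharst and L. Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. \textbf{27} (2014).

\bibitem{Klosin} K. Klosin, \emph{On Ihara's lemma for degree one and two cohomology over imaginary quadratic fields}, arXiv preprint, 2013.

\bibitem{Lazard} M. Lazard, \emph{Les z\'eros des fonctions analytiques d'une variable sur un corps valu\'e complet}, Publ. Math. IH\'ES \textbf{14} (1962).

\bibitem{Liu} R. Liu, \emph{Cohomology and duality for $(\varphi,\Gamma)$-modules over the Robba ring}, Int. Math. Res. Not. (2008).

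\bibitem{LWX} R. Liu, D. Wan and L. Xiao, \emph{The eigencurve over the boundary of weight space}, Duke Math. J. \textbf{166} (2017).

\bibitem{Marshall} S. Marshall, \emph{Bounds for the multiplicities of cohomological automorphic forms on $\GL_2$}, Ann. of Math. \textbf{175} (2012).

\bibitem{Paskunas} V. Pa\v{s}k\=unas, \emph{The image of Colmez's Montreal functor}, Publ. Math. IH\'ES \textbf{118} (2013).

\bibitem{PT} V. Pa\v{s}k\=unas and S.-N. Tung, \emph{Finiteness properties of the category of mod $p$ representations of $\GL_2(\bfQ_p)$}, Forum Math. Sigma \textbf{9} (2021); arXiv:2104.08948.

\bibitem{Ribet} K. Ribet, \emph{Congruence relations between modular forms}, Proceedings of the International Congress of Mathematicians (Warsaw, 1983), PWN, 1984.

\bibitem{Serban} V. Serban, \emph{A finiteness result for $p$-adic families of Bianchi modular forms}, J. Number Theory \textbf{233} (2022); arXiv:1902.03217.

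\end{thebibliography}

\end{document}
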